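\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\KHI}{KHI}
\DeclareMathOperator{\SHI}{SHI}
\DeclareMathOperator{\SFH}{SFH}
\newcommand{\HFK}{\widehat{\mathrm{HFK}}}
\newcommand{\HFKm}{\mathrm{HFK}^-}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}

\newtheorem{THE}{Theorem}[section]
\newtheorem{LE}[THE]{Lemma}
\newtheorem{PR}[THE]{Proposition}
\newtheorem{COR}[THE]{Corollary}
\theoremstyle{definition}
\newtheorem{DEF}[THE]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\title{Two-torsion in instanton homology and the detection of the unknot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

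\begin{abstract}
We prove that the singular instanton homology $I^\sharp(K;\Z)$ of every non-trivial knot in $S^3$ has $2$-torsion, and that the module $I^\sharp(K;\C)$ is free only for the unknot. This is the instanton version, for knots, of Shumakovitch's conjecture on Khovanov homology. We also prove the corresponding statement for two-component links and for algebraically split links. By a similar method we show that the next-to-top term in the knot Floer homology of a non-trivial knot is at least as large as the top term, which answers questions of Baldwin--Vela-Vick and Sivek.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{KM-unknot}, Kronheimer and Mrowka defined the singular instanton homology $I^\sharp(L)$ of a link $L\subset S^3$ and related it to Khovanov homology by a spectral sequence. They deduced that Khovanov homology detects the unknot. Each component $K$ of $L$ acts on both theories by an operator $X_K$ of square zero. Module structures of this kind were later used to detect the unlinks \cite{HN}, the Hopf links \cite{BSX} and, in the $\mathfrak{sl}(3)$ setting, the planar theta graph \cite{Xie-theta}. Xie and Zhang \cite{XZ-forest} proved that the links with Khovanov homology of minimal rank are the \emph{forests of unknots}. These are the links built from the empty link by repeatedly adding a split unknot or a meridian of an existing component.

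All these results assume that the homology is small. Shumakovitch \cite{Shu} conjectured a detection result with no such assumption: the Khovanov homology of a link has $2$-torsion unless the link is a forest of unknots. The same question for $I^\sharp$ was studied by Li and Ye \cite{LY}. They found $2$-torsion for knots of unknotting number one and for knots of genus one with non-trivial Alexander polynomial. Bhat, Li and Ye \cite{BLY} found it for non-trivial fibered knots. In this paper we answer the question for all knots.

\begin{THE}\label{main}
For a knot $K\subset S^3$, the three conditions below are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $K$ is the unknot;
\item $I^\sharp(K;\Z)$ has no $2$-torsion;
\item $I^\sharp(K;\C)$ is a free module over $\C[X_K]/(X_K^2)$.
\end{enumerate}
If $K$ has genus $g\ge 1$, then $I^\sharp(K;\Z)$ has at least $\frac15\dim\KHI(K,g)$ cyclic summands of even order.
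\end{THE}

Here $\KHI(K,g)$ is the top Alexander grading of instanton knot homology, which is never zero \cite{KM-suture}. For links we have the following.

\begin{THE}\label{main-link}
Let $K$ be a component of a link $L\subset S^3$. Suppose that $I^\sharp(L;\Z)$ has no $2$-torsion or, more generally, that $I^\sharp(L;\C)$ is free over $\C[X_K]/(X_K^2)$. Then $K$ bounds an embedded disk which meets each of the other components transversely in at most one point.
\end{THE}

The \emph{linking graph} of $L$ has a vertex for each component and an edge for each pair of components with non-zero linking number.

\begin{COR}\label{forest}
Suppose the linking graph of $L$ has no cycles; for example, $L$ has two components or is algebraically split. Then $I^\sharp(L;\Z)$ has no $2$-torsion if and only if $L$ is a forest of unknots.
\end{COR}

There is a closely related problem in Heegaard Floer theory. Baldwin and Vela-Vick \cite{BVV} proved that $\HFK(K,g-1)\neq0$ for fibered knots of genus $g\ge1$, and asked whether this holds for all knots. Sivek asked whether this group is always at least as large as $\HFK(K,g)$. Ni \cite{Ni} proved the inequality when $\HFK(K,g)$ is supported in a single $\Z/2$-grading. We prove it in general.

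\begin{THE}\label{main-HF}
Let $K\subset S^3$ be a knot of genus $g\ge1$. Then
\[
\dim\HFK(K,g-1)\ \ge\ \dim\HFK(K,g)\ >\ 0 .
\]
Moreover $\HFKm(K)$ has a direct summand $\F[U]/(U)$.
\end{THE}

The proofs use a theta graph $K\cup\alpha$, where $\alpha$ is a non-separating arc on a minimal genus Seifert surface. Twisting the surface along $\alpha$ changes a crossing of $K$. The cobordism of this crossing change carries two bundles, so it induces two maps. If the instanton module is free, we show that one of the maps is injective on the top Alexander grading and the other is zero there, as if the crossing were nugatory. On the other hand, excision along the Seifert surface shows that the two maps have the same rank on that grading.

The fact that a crossing change and its reverse compose to the module action goes back to \cite{AD,AE}, and the version for saddles is in \cite{JMZ}. Gujral and Wang \cite{GujW} applied it to Shumakovitch's conjecture. What we add is a way of separating the Alexander degrees of these maps in the singular theory (Proposition \ref{raise}) and the comparison of ranks (Lemmas \ref{equal-rank} and \ref{convex}). The disks of Theorem \ref{main-link} also appear in \cite{XZ-forest}, where they come from a rank hypothesis.

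We do not prove Shumakovitch's conjecture for Khovanov homology, and we leave the instanton version open for links which have all the disks of Theorem \ref{main-link} and a cycle in the linking graph.

Throughout, $\F=\Z/2$. Instanton homology has coefficients in $\C$ when no ring is shown, and Heegaard Floer homology has coefficients in $\F$.

\section{The instanton module of a link}
In this section we recall what we need about singular instanton homology. We then express both freeness and $2$-torsion in terms of a single number $r(L)$.

\subsection{Singular instanton homology}
The results of this subsection are taken from \cite{KM-unknot,KM-suture,XZ-excision}; there is a convenient summary in \cite[Section 2]{LXZ}.

Let $L$ be a link in a closed oriented $3$-manifold $Y$, and let $\omega$ be a $1$-manifold with $\partial\omega=\omega\cap L$. If the triple is admissible, it has a relatively $\Z/4$-graded homology $I(Y,L,\omega)$. A cobordism $(W,S,\Omega)$ induces a homogeneous map, well defined up to sign. The surface $\Omega$ is allowed to meet $S$ transversely, and its closed components matter only through their class in $H_2(W;\Z/2)$. By the index formula, adding to $\Omega$ a closed surface $E$ with $E\cdot E$ odd and $E\cdot S$ even changes the degree by $2$. Blowing up a point away from $S$ leaves the map unchanged. If the exceptional sphere is also added to $\Omega$, the map becomes zero.

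A two-dimensional homology class $\zeta$ gives an operator $\mu(\zeta)$ of degree $2$, linear in $\zeta$, which can also be inserted into cobordism maps. (It is denoted $\mu^{\mathrm{orb}}$ in \cite{XZ-excision}.) Write $I^{(2)}(Y,L,\omega)$ for the generalized $2$-eigenspace of the point class.

\begin{DEF}
Let $R\subset Y$ be a connected closed oriented surface of genus $h\geq 1$, transverse to $L$ and $\omega$ and disjoint from $\partial\omega$. Put $n=|R\cap L|$. We call $R$ \emph{good} if either $n\ge3$ is odd, or $n=0$ and $|R\cap\omega|$ is odd.
\end{DEF}

\begin{PR}\label{good}
Let $R$ be a good surface in a connected manifold $Y$.
\begin{enumerate}
\item The eigenvalues of $\mu(R)$ on $I^{(2)}(Y,L,\omega)$ are integers of absolute value at most $2h-2+n$. We write $I(Y,L,\omega|R)$ for the generalized eigenspace of $2h-2+n$.
\item Let $u$ be a simple closed curve, or an arc with both ends on $L$, in a parallel copy of $R$. There is an isomorphism
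\[
I(Y,L,\omega|R)\cong I(Y,L,\omega\cup u|R)
\]
which commutes up to sign with the maps of handles attached away from a neighborhood of $R$.
\end{enumerate}
\end{PR}

Part (1) is \cite[Corollary 7.2]{KM-suture} and \cite[Proposition 6.1]{XZ-excision}. For part (2), apply the excision theorem (\cite[Theorem 7.7]{KM-suture}, \cite[Proposition 6.4]{XZ-excision}) to $Y$ and a copy of $S^1\times R$ containing $u$. The top eigenspace of the latter is one-dimensional \cite[Proposition 6.7]{XZ-excision}, and the excision cobordism is a product away from $R$.

A \emph{based link} is an oriented link $L$ with a base point. We always write $K$ for the component containing the base point, and $L'=L\setminus K$. The \emph{earring} is a small meridian at the base point, together with an arc $\omega$ joining it to $K$. The homology of $L$ with its earring is $I^\natural(L)$. By definition $I^\sharp(L)=I^\natural(L\sqcup U)$, where $U$ is a split unknot carrying the base point. We will use the following facts for links in $S^3$.
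\begin{itemize}
\item Three links which form an unoriented skein triple away from $\omega$ fit into an exact triangle of saddle maps \cite[Section 6]{KM-unknot}.
\item Excision along the torus around the earring gives an isomorphism
\begin{equation}\label{kunneth}
I^\natural(L\sqcup J)\cong I^\natural(L)\otimes I^\sharp(J)
\end{equation}
over any field, natural for split cobordisms \cite[Section 5]{KM-unknot}. The link $J$ may carry arcs of its own.
\item Oriented cobordisms in $[0,1]\times S^3$ induce maps on $I^\sharp$ with canonical signs. For standard cobordisms between unlinks these are the maps of the Frobenius algebra $\C[X]/(X^2)$ \cite[Section 8]{KM-unknot}.
\item A link with $k$ components has $\dim I^\sharp(L)\ge2^k$ \cite{KM-Ras}. The dimensions of $I^\sharp$ and $I^\natural$ are at most those of unreduced and reduced Khovanov homology, over any field \cite{KM-unknot}. The group $I^\natural$ has dimension $1$ for the unknot and $3$ for the trefoil.
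\end{itemize}

For a component $K_1$ of $L$, let $X_{K_1}$ be one half of the map induced by the product cobordism with a trivial handle attached to $[0,1]\times K_1$. It has degree $2$.

\subsection{The Alexander operator}\label{sec-A}
Let $N$ be a tubular neighborhood of $K$ which contains the earring. Let $Y^\circ$ be its exterior and let $\lambda\subset\partial N$ be a longitude. Inside $N$, cut along thin tori around $K$ and around the meridian, and reglue as in \cite[Proposition 5.7]{KM-unknot}. One piece is $S^3$ containing a Hopf link with an arc, and its homology is $\C$. The other piece is
\[
Z_\lambda=Y^\circ\cup(T^\circ\times S^1),
\]
where $T^\circ$ is a once-punctured torus, $\partial T^\circ$ is glued to $\lambda$, and $S^1$ is glued to the meridian. Excision gives an isomorphism
\begin{equation}\label{excise}
I^\natural(L)\cong I^{(2)}(Z_\lambda,L',\omega),
\end{equation}
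for links in any closed oriented $3$-manifold. The excision cobordism is a product over $Y^\circ$. Hence \eqref{excise} intertwines the maps of cobordisms supported in $Y^\circ$, including those with $\mu$-classes inserted there.

A trivial handle on $K$ lies inside the thin solid torus. It therefore acts through the one-dimensional homology of the first piece, where an operator of degree $2$ vanishes. So
\begin{equation}\label{Xzero}
X_K=0\quad\text{on } I^\natural(L).
\end{equation}

Now let $L\subset S^3$ and let $\lambda$ be the Seifert longitude. Fix once and for all a section of $T^\circ\times S^1\to T^\circ$ which is bounded by $\lambda$ and meets $\omega$ once. It caps off any Seifert surface $F$ of $K$ to a closed surface $\bar F\subset Z_\lambda$, whose homology class does not depend on $F$.

\begin{DEF}
The \emph{Alexander operator} $A$ on $I^\natural(L)$ is the operator which corresponds to $\mu(\bar F)$ under \eqref{excise}. Suppose $F$ has genus $g$, meets $L'$ transversely in $n$ points, and $\bar F$ is good. Then $V(L,F)$ denotes the generalized eigenspace of $A$ for the eigenvalue $2g+n$.
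\end{DEF}

When $\bar F$ is good, no eigenvalue of $A$ exceeds $2g+n$ by Proposition \ref{good}. We call $F$ \emph{minimal} if it minimizes $2g+n$ and, subject to this, minimizes $n$.

\begin{PR}\label{nonzero}
Suppose $L$ is non-split and is not the unknot, and let $F$ be minimal.
\begin{enumerate}
\item If $L=K$, then $V(K,F)\cong\KHI(K,g)\neq0$.
\item In general, add three or four small meridians of $K$ to $L$, so that $\bar F$ is good for the resulting link $\tilde L$. Then $V(\tilde L,F)\neq0$.
\end{enumerate}
\end{PR}
\begin{proof}
Let $(M,\gamma)$ be the sutured complement of $F$, and let $T=L'\cap M$. Since $L$ is non-split, $M\setminus T$ is irreducible. By minimality, $F\setminus L'$ is incompressible in the link complement, and $R_\pm(\gamma)$ minimize the Thurston norm in which intersections with $T$ are counted. No arc of $T$ has both ends on the same side of $F$: tubing along such an arc would preserve $2g+n$ and decrease $n$. So $(M,\gamma,T)$ is taut.

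The pair $(Z_\lambda,\bar F)$ is a closure of $(M,\gamma,T)$, with the added meridians serving as auxiliary strands. Changing $\omega$ to the standard choice for a closure has no effect, by Proposition \ref{good}(2). The eigenspace in question is therefore $\SHI(M,\gamma,T)$, which is non-zero for taut triples by \cite[Theorem 7.12]{KM-suture} and \cite[Section 7]{XZ-excision}. For knots it is $\KHI(K,g)$ by \cite[Section 7]{KM-suture}.
\end{proof}

\subsection{Local maps}
Suppose two based links $L_0,L_1$ agree outside a ball $B$ disjoint from the earring, and meet $B$ in tangles $T_0,T_1$. Gluing $T_1$ to the mirror of $T_0$ gives a link $J\subset S^3$. A cobordism from $L_0$ to $L_1$ is \emph{local} if it is a product except that $[0,1]\times B$ is replaced by a piece $Q$ bounded by $(S^3,J)$. Such a piece defines a class $[Q]\in I^\sharp(J)$. The next lemma is a standard use of \eqref{kunneth}; compare \cite{BHL}.

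\begin{LE}\label{local}
There is a homogeneous linear map
\[
\rho:I^\sharp(J)\to\Hom(I^\natural(L_0),I^\natural(L_1))
\]
with the following properties, for homogeneous $\nu\in I^\sharp(J)$.
\begin{enumerate}
\item A local cobordism induces $\pm\rho([Q])$. This remains true, with the same sign, when a class $\mu(\zeta)$ is inserted in $Q$.
\item The composite of $\rho(\nu)$ with a local cobordism, in either order, is $\pm\rho(\nu')$. The class $\nu'$ depends only on $\nu$ and on the local piece.
\item $\rho(\nu)$ commutes with any cobordism supported away from $B$, up to a sign which depends on $\nu$ only through the parity of its degree.
\end{enumerate}
\end{LE}
\begin{proof}
Remove the place for $Q$ from $[0,1]\times S^3$, together with a neighborhood of an arc joining it to the incoming end. What remains is a cobordism $C$ from $L_0\sqcup J$ to $L_1$. Using \eqref{kunneth}, put $\rho(\nu)x=I^\natural(C)(x\otimes\nu)$. A local cobordism is the split union of $Q$ and the product on $L_0$, followed by $C$. This proves (1). For (2), slide the local piece across $C$ to $J$. For (3), slide the other cobordism across $C$ to $L_0$.
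\end{proof}

The lemma applies to $I^\sharp(L_k)=I^\natural(L_k\sqcup U)$ as well, and we use the same letter $\rho$ there.

Suppose $T_0=T_1$ is a trivial tangle with $k\le2$ strands. Then $J$ is an unlink, and $I^\sharp(J)=(\C[X]/(X^2))^{\otimes k}$ is spanned by disks with trivial handles. It follows that $X_{K_1}^2=0$. It also follows that an oriented saddle with feet on $K_1$ and $K_2$, followed by its reverse, induces
\begin{equation}\label{tube}
\pm(X_{K_1}+X_{K_2}).
\end{equation}
If all the strands lie on one component $K_1$, then
\begin{equation}\label{universal}
\rho(\nu)=\pm(s+s'X_{K_1}),
\end{equation}
where $s+s'X$ is the image of $\nu$ under multiplication. The numbers $s,s'$ do not depend on the link outside $B$. In particular they can be computed on $I^\sharp$ of the unknot.

\subsection{The module structure}
Put a kink in $K$, with the base point on the small loop. The skein triangle of its crossing is
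\begin{equation}\label{triangle}
\cdots\to I^\natural(L)\to I^\natural(L)\xrightarrow{\ i\ }I^\sharp(L)\xrightarrow{\ j\ }I^\natural(L)\to\cdots
\end{equation}
where $i$ splits off the based unknot $U$ and $j$ merges it back. We define
\[
r(L):=\dim\ker i=\operatorname{codim}\im j=\dim I^\natural(L)-\tfrac12\dim I^\sharp(L).
\]
The following lemma collects known consequences of the skein triangle; see \cite[Section 7]{KM-Tait} and \cite{Xie-earring}.

\begin{LE}\label{module}
Let $L\subset S^3$ be a based link.
\begin{enumerate}
\item $X_K=\pm\, i\circ j$ on $I^\sharp(L)$.
\item $\ker X_K/\im X_K$ has dimension $2r(L)$. Hence $I^\sharp(L)$ is free over $\C[X_K]/(X_K^2)$ if and only if $r(L)=0$.
\item $I^\sharp(L;\Z)$ has at least $r(L)$ cyclic summands of even order.
\item Adding a meridian of any component doubles $\dim I^\sharp$, $\dim I^\natural$ and $r$.
\end{enumerate}
\end{LE}
\begin{proof}
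(1) The bands for $i$ and $j$ differ by a half twist, which is undone by turning $U$ over. By \eqref{kunneth} this acts by a sign. So $j$ is the reverse of $i$ up to sign, and $ij=\pm(X_K+X_U)$ by \eqref{tube}. The last term vanishes by \eqref{Xzero}.

(2) Let $\hat I$ be the homology of $L\sqcup U$ with earrings on both $K$ and $U$. When $L$ is the unknot, the integral version of $\hat I$ is $\Z^2\oplus\Z/2$, as computed in the proof of \cite[Proposition 5.4]{Xie-theta}. So \eqref{kunneth} gives
\[
\dim_\C\hat I=2\dim_\C I^\natural(L),\qquad \dim_\F\hat I=4\dim_\F I^\natural(L).
\]
A crossing of $K$ with its earring gives an exact triangle
\[
\cdots\to\hat I\to I^\sharp(L)\to I^\sharp(L)\to\hat I\to\cdots
\]
whose middle map is local, and so has the form \eqref{universal}. For the unknot this map has rank one. It is therefore a non-zero multiple of $X_K$ for every $L$. We obtain $\rank X_K=\dim I^\sharp(L)-\dim I^\natural(L)$, which is equivalent to (2).

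(3) The same triangle over $\F$ gives
\[
\dim I^\sharp(L;\F)\ge2\dim I^\natural(L;\F)\ge2\dim I^\natural(L;\C)=\dim I^\sharp(L;\C)+2r(L).
\]
Now apply the universal coefficient theorem.

(4) Both resolutions of a crossing of the new meridian are isotopic to $L$, and the map between them has the form \eqref{universal}. The Hopf link has $\dim I^\sharp=4$, so $s=s'=0$.
\end{proof}

For a Hopf link $H$ we have $\dim I^\sharp(H)=4$ and $r(H)=0$. So $I^\sharp(H)$ is free of rank two over $\C[X]/(X^2)$, where $X$ is the operator of either component.

\section{Crossing changes}
In this section we construct local maps which reverse a crossing change and which raise or lower the eigenvalues of $A$.

\subsection{The two handle maps}
Let $c\subset S^3\setminus L$ be an unknot, and let $W$ be the trace of $(-1)$-surgery on $c$. Then $H_2(W;\Z)$ is generated by a sphere $E$ of square $-1$. For $\epsilon\in\{0,1\}$, let $h_\epsilon$ be the map induced by $W$ and $[0,1]\times L$, with
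\[
\Omega=([0,1]\times\omega)\cup\epsilon E .
\]

\begin{LE}\label{loop}
Let $\ell\subset Y^\circ\setminus(L'\cup c)$ be a closed $1$-manifold which has odd linking number with $c$. Spanning surfaces for $\ell$, before and after the surgery, identify the groups defined with $\omega$ and with $\omega\cup\ell$. Under these identifications $h_1$ becomes, up to sign, the map $h_0$ for $\omega\cup\ell$.
\end{LE}
\begin{proof}
The two spanning surfaces and $[0,1]\times\ell$ form a closed surface in $W$. Its intersection number with $E$ is the linking number of $\ell$ and $c$. So it is homologous to $E$ modulo $2$.
\end{proof}

\begin{LE}\label{surgery}
Suppose $L=K$ is a knot, and let $K^{\pm1}$ be its image under $(\pm1)$-surgery on $c$. For each $\epsilon$ there are a vector space $C_\epsilon$ and exact triangles
\begin{gather*}
\cdots\to I^\natural(K)\xrightarrow{h_\epsilon}I^\natural(K^{-1})\to C_\epsilon\to\cdots\\
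\cdots\to I^\natural(K^{+1})\to I^\natural(K)\to C_\epsilon\to\cdots
\end{gather*}
If $c$ is a meridian of $K$, then $C_\epsilon=0$.
\end{LE}
\begin{proof}
Apply Floer's exact triangle \cite[Theorem 2.1]{Sca} to $c\subset Z_\lambda$, and transfer it to $I^\natural$ by \eqref{excise}. For $\epsilon=0$ use $\omega$. For $\epsilon=1$ add a meridian of $c$ to $\omega$ and use Lemma \ref{loop}. In both triangles $C_\epsilon$ is the homology of $K$ with its earring in the $0$-surgery, with the surgery core added to the chosen $1$-manifold. If $c$ is a meridian of $K$, the $0$-surgery contains a sphere which meets the singular set once. Then there are no flat connections.
\end{proof}

Together with \eqref{Xzero} and \eqref{universal}, this shows that when $c$ is a meridian of $K$, the map $h_0$ is a non-zero scalar on $I^\natural(L)$ for every based link $L$.

\subsection{Raising and lowering maps}
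\begin{DEF}
A \emph{crossing pair} consists of based links $L_+,L_-$ which agree outside a ball $B$ disjoint from the earring, and which have a positive and a negative crossing in $B$ respectively. Both strands in $B$ are required to lie on the based component.
\end{DEF}

There are two circles in $B$ which go around both strands. The circle $c$ has linking number $0$ with $K$, and $(-1)$-surgery on it turns $L_+$ into $L_-$. We write $a_0,a_1$ for its two handle maps. The circle $c'$ has linking number $2$, and $(-1)$-surgery on it turns $L_-$ into $L_+$. We write $b_0,b_1$ for its handle maps. For local cobordisms from $L_-$ to $L_+$, the link $J$ is a Hopf link $H$.

\begin{PR}\label{raise}
For every crossing pair there are maps $n_+,n_-$ from the homology of $L_-$ to that of $L_+$, defined on both $I^\natural$ and $I^\sharp$, such that:
\begin{enumerate}
\item $n_\pm$ commute with $i$ and $j$ up to sign;
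\item $An_\pm-n_\pm A=\pm2n_\pm$ on $I^\natural$;
\item on $I^\sharp$ we have $a_1n_\pm=0$, while $a_0n_\pm$ and $n_\pm a_0$ equal $4X_K$ up to sign.
\end{enumerate}
\end{PR}

The operator $A$ is not local and is not defined on $I^\sharp$. The main point is that its commutator with a local map is again local.

\begin{LE}\label{commutator}
For $\epsilon=0,1$ there are homogeneous classes $\nu_\epsilon,\nu'_\epsilon\in I^\sharp(H)$ with the following properties. The degrees of $\nu_0$ and $\nu_1$ differ by $2$, and so do those of $\nu_\epsilon$ and $\nu'_\epsilon$. For every crossing pair, the map $\rho(\nu_\epsilon)$ on $I^\natural$ is a non-zero multiple of $b_\epsilon$, and
\[
A\rho(\nu_\epsilon)-\rho(\nu_\epsilon)A=\rho(\nu'_\epsilon).
\]
\end{LE}
\begin{proof}
Attach $(-1)$-framed handles along $c'$ and along four small meridians in $B$, two on each strand of $L_-$. This gives a local cobordism $W$ from $L_-$ to $L_+$, with local piece $Q$. Let $S=[0,1]\times K$. Orient the exceptional spheres $E,E_1,\dots,E_4$ so that $E\cdot S=2$ and $E_k\cdot S=1$. The class
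\[
\zeta=2E-E_1-E_2-E_3-E_4
\]
has intersection number zero with each of the two sheets of $S\cap Q$. So it is represented by a closed surface in $Q\setminus S$. Add $\epsilon E$ to $\Omega$. Let $\nu_\epsilon=[Q]$, and let $\nu'_\epsilon$ be the class of $Q$ with $\mu(\zeta)$ inserted. These classes have the stated degrees.

We can attach the handle on $c'$ first or last. The level between the two groups of handles is then $(S^3,L_+)$ or $(S^3,L_-)$ respectively. Since the meridional handles act by non-zero scalars, $\rho(\nu_\epsilon)$ is a non-zero multiple of $b_\epsilon$.

Surgery on $c'$ increases framings of $K$ by $4$, and so does surgery on the four meridians. The two middle levels therefore have the same Seifert longitude $\lambda$ on $\partial N$. Let $F_+$ and $F_-$ be Seifert surfaces at these levels. Their difference is a closed cycle in the exterior $W^\circ$ of $S$. If we cap off the part of $S$ below either level with Seifert surfaces, we obtain the classes $-2E$ and $-\sum E_k$. Since $H_2(Y^\circ)=0$, the group $H_2(W^\circ)$ injects into $H_2(W)$. Hence
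\[
[F_+-F_-]=\pm\zeta\quad\text{in }H_2(W^\circ),
\]
with a sign that depends only on conventions. We absorb it into $\nu'_\epsilon$.

As $E\cdot S$ is even, we may represent $E$ modulo $2$ by a closed surface in $W^\circ$. Now apply \eqref{excise} at every level of $W$, always with the longitude $\lambda$. In the resulting cobordism $\zeta=[\bar F_+]-[\bar F_-]$. The meridional handles act by scalars, so inserting $\mu(\bar F_+)$ gives $A\rho(\nu_\epsilon)$, and inserting $\mu(\bar F_-)$ gives $\rho(\nu_\epsilon)A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{raise}]
Let $\mathcal N=I^\sharp(H)/XI^\sharp(H)$, a graded vector space of dimension two. By \eqref{Xzero}, the action $\rho$ on $I^\natural$ factors through $\mathcal N$.

We first consider an example. Let $L_+$ be the right-handed trefoil, drawn as a closed $2$-braid. Then $L_-$ is an unknot and $c'$ is the braid axis. The result of $(+1)$-surgery on $c'$ is again an unknot. The second triangle of Lemma \ref{surgery} gives $\dim C_\epsilon\le2$, and the first then shows that $b_\epsilon\neq0$. So if $x$ generates $I^\natural(L_-)$, the elements $\rho(\nu_0)x$ and $\rho(\nu_1)x$ are non-zero and have different degrees. It follows that $\nu_0,\nu_1$ form a basis of $\mathcal N$, and that $\nu\mapsto\rho(\nu)x$ is injective on $\mathcal N$.

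Define an operator $D$ of degree $2$ on $\mathcal N$ by $D\nu_\epsilon=\nu'_\epsilon$. By Lemma \ref{commutator},
\begin{equation}\label{D}
A\rho(\nu)-\rho(\nu)A=\rho(D\nu)\quad\text{on }I^\natural
\end{equation}
for all $\nu\in\mathcal N$ and all crossing pairs. An operator of degree $2$ on a $\Z/4$-graded space has spectrum symmetric about zero. So $A=0$ for the unknot, and by Proposition \ref{nonzero} the eigenvalues of $A$ for the trefoil are $2,0,-2$. In the example, \eqref{D} identifies $D$ with the restriction of $A$ to a two-dimensional subspace. The spectrum of $D$ is symmetric too, so its eigenvalues are $\pm2$. Thus $D^2=4$.

Let $L_o$ be the oriented resolution of the crossing. Let $\theta\in I^\sharp(H)$ be the class of the saddle from $L_-$ to $L_o$ followed by the saddle from $L_o$ to $L_+$. Choose a lift $\theta'\in I^\sharp(H)$ of $D\theta$ which is homogeneous of degree $\deg\theta+2$. Put
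\[
n_\pm=\rho(2\theta\pm\theta').
\]
Property (1) follows from Lemma \ref{local}(3). Property (2) follows from \eqref{D} and $D^2=4$.

It remains to prove (3). By Lemma \ref{local}(2), the composites $a_\epsilon\rho(\nu)$ and $\rho(\nu)a_\epsilon$ have the form \eqref{universal}. So they can be computed on the crossing pair given by the one-crossing diagrams of the unknot. There $c$ bounds a disk in the complement of the knot, and $a_1=0$ by the blow-up formula. Hence $a_1\rho(\nu)=0$ for every $\nu$ and every crossing pair.

The circle $c$ bounds a disk in $B\setminus L_o$. If we attach the handle at the level of $L_o$, we see that $a_0\rho(\theta)$ is induced by the blow-up of a saddle followed by its reverse. By \eqref{tube} it equals $\pm2X_K$. The same argument applies to $\rho(\theta)a_0$.

The maps $a_0\rho(\theta')$ and $\rho(\theta')a_0$ therefore have degree zero, so $s'=0$ in \eqref{universal} for both. The scalar $s$ can be computed on $I^\natural$ of the unknot, where $\rho(\theta')=0$ by \eqref{D}. So both maps vanish, and (3) follows.
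\end{proof}

\section{The detection of the unknot}
In this section we prove Theorems \ref{main} and \ref{main-link} and Corollary \ref{forest}.

\subsection{Theta graphs on a Seifert surface}\label{sec-theta}
Let $F$ be a Seifert surface for $K$ such that $\bar F$ is good. Let $\alpha\subset F$ be a properly embedded arc which misses $L'$ and the base point. Take a thin disk which meets $F$ transversely along $\alpha$ and meets $L$ only in $\partial\alpha$, and let $c$ be its boundary. Write $L^{\pm1}$ for the image of $L$ under $(\pm1)$-surgery on $c$. Then $(L^{+1},L)$ and $(L,L^{-1})$ are crossing pairs, with handle maps
\[
I^\natural(L^{+1})\xrightarrow{\ a_\epsilon\ }I^\natural(L)\xrightarrow{\ a'_\epsilon\ }I^\natural(L^{-1}).
\]

Since $c$ is disjoint from $F$, the surface $F$ is a Seifert surface for all three links. The eigenvalues of $A$ are thus at most $2g+n$ in all three groups. The class $E$ can be represented in the exterior of $[0,1]\times K$, so the four maps commute with $A$. We write $V=V(L,F)$.

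We also have
\begin{equation}\label{commute}
a'_1a_0=\pm a'_0a_1 .
\end{equation}
Indeed, the composite cobordism consists of handles along two parallel copies of $c$, and an isotopy in a solid torus around $c$ exchanges the copies. This gives a diffeomorphism of the cobordism which exchanges the two exceptional classes and is the identity on the incoming end. On the outgoing end it is supported in a solid torus disjoint from the link, so it is isotopic to the identity there.

\begin{LE}\label{bounds}
For every arc $\alpha$ as above,
\[
\rank(a'_0|_V)\ge\dim V-2r(L),\qquad \rank(a'_1|_V)\le3r(L).
\]
\end{LE}
\begin{proof}
Let $\pi:I^\natural(L)\to V$ be the projection along the other generalized eigenspaces. Put
\[
V_0=V\cap\im j,\qquad P=\pi(\ker i).
\]
Then $V_0$ has codimension at most $r(L)$ in $V$, and $\dim P\le r(L)$. Let $x\in V_0$ and write $x=j\tilde x$. By Lemma \ref{module}(1) we have $X_K\tilde x=\pm ix$. The handle maps commute with $i$ and $j$ up to sign, since they are supported away from the base point.

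Suppose first that $a'_0x=0$. Then $ja'_0\tilde x=0$, so $a'_0\tilde x=iy$ for some $y\in I^\natural(L^{-1})$. Apply the map $n_-$ of the pair $(L,L^{-1})$. Proposition \ref{raise} gives
\[
n_-y\pm4x\in\ker i .
\]
Since $n_-$ lowers eigenvalues, $\pi(n_-y)=0$. Hence $x\in P$. The kernel of $a'_0$ on $V_0$ is therefore contained in $P$, which proves the first inequality.

Now let $x\in V_0$ be arbitrary, and use the map $n_+$ of the pair $(L^{+1},L)$. It raises eigenvalues, so $n_+x=0$. Hence $n_+\tilde x=iy$ for some $y\in I^\natural(L^{+1})$. Applying $a_0$ and $a_1$, we obtain
\[
a_0y\pm4x\in\ker i,\qquad a_1y\in\ker i .
\]
Let $y_0$ be the component of $y$ in $V(L^{+1},F)$. Then $a_0y_0\pm4x\in P$ and $a_1y_0\in P$. By \eqref{commute},
\[
4a'_1x\ \in\ \pm a'_0a_1y_0+a'_1P\ \subset\ a'_0P+a'_1P .
\]
So $a'_1V_0$ has dimension at most $2r(L)$, which proves the second inequality.
\end{proof}

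\begin{LE}\label{equal-rank}
Suppose $\alpha$ meets $u\subset F$ transversely in one point, where $u$ is either
\begin{enumerate}[label=(\roman*)]
\item a simple closed curve in $F\setminus L'$, or
\item an embedded arc, with interior disjoint from $L'$, which joins two points of the same component of $L'$.
\end{enumerate}
Then $\rank(a'_0|_V)=\rank(a'_1|_V)$.
\end{LE}
\begin{proof}
In case (i), put $\ell=u$. In case (ii), close up $u$ by an arc of $L'$ and push the result off $L'$ to obtain $\ell$. If this loop has odd linking number with $K$, add to it a parallel copy of a component of $L'$ which has odd linking number with $K$. Such a component exists because $n$ is odd in case (ii).

In both cases $\ell$ has even linking number with $K$, before and after the surgery. It has odd linking number with $c$, because the disk bounded by $c$ misses $L'$ and meets $u$ once. By Lemma \ref{loop}, $a'_1$ is identified with the handle map $h_0$ for $\omega\cup\ell$. The spanning surfaces of $\ell$ can be taken in $Y^\circ$, so the identifications commute with $A$.

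In case (ii), thin strips along $L'$ identify the groups for $\omega\cup\ell$ with those for $\omega\cup u$. The strips are disjoint from $c$, so this identification commutes with the handle map as well as with $A$. In both cases, then, $a'_1|_V$ has the same rank as the map $h_0$ on
\[
I(Z_\lambda,L',\omega\cup u\,|\,\bar F).
\]
Since $c$ is disjoint from $\bar F$, Proposition \ref{good}(2) identifies this map with $h_0$ on $I(Z_\lambda,L',\omega|\bar F)$, which is $a'_0|_V$.
\end{proof}

\begin{PR}\label{key}
Suppose $\bar F$ is good. If $F$ has positive genus, or if some component of $L'$ meets $F$ more than once, then
\[
\dim V(L,F)\le5r(L).
\]
\end{PR}
\begin{proof}
If $F$ has positive genus, let $u$ be a non-separating curve and let $\alpha$ be an arc which crosses it once. Otherwise $F$ is a disk. Join two points of the same component of $L'$ by an arc $u$, and let $\alpha$ be an arc which crosses $u$ once. In either case Lemmas \ref{bounds} and \ref{equal-rank} give $\dim V-2r(L)\le3r(L)$.
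\end{proof}

\subsection{Knots and links}
\begin{proof}[Proof of Theorem \ref{main}]
The unknot has $I^\sharp(K;\Z)=\Z^2$, so (a) implies (b). By Lemma \ref{module}, (b) implies $r(K)=0$, which is equivalent to (c). Suppose $K$ has genus $g\ge1$, and let $F$ be a Seifert surface of that genus. Propositions \ref{nonzero} and \ref{key} give
\[
5r(K)\ge\dim\KHI(K,g)>0 .
\]
So (c) implies (a). The last assertion follows from Lemma \ref{module}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-link}]
Put the base point on $K$. Then $r(L)=0$ by Lemma \ref{module}. If $L=L_1\sqcup L_2$ is split and $K\subset L_1$, then \eqref{kunneth} gives $r(L)=r(L_1)\dim I^\sharp(L_2)$, so $r(L_1)=0$. A disk for $K$ in $L_1$ can be isotoped off a ball containing $L_2$. We may therefore assume that $L$ is non-split and is not the unknot.

Let $F$ be minimal and let $\tilde L$ be as in Proposition \ref{nonzero}. Then $V(\tilde L,F)\neq0$, while $r(\tilde L)=0$ by Lemma \ref{module}(4). By Proposition \ref{key}, $F$ is a disk which meets every other component at most once.
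\end{proof}

\begin{proof}[Proof of Corollary \ref{forest}]
A forest of unknots with $k$ components has Khovanov homology of dimension $2^k$ over $\F$. So $I^\sharp$ has dimension $2^k$ over both $\F$ and $\C$, and there is no $2$-torsion.

Conversely, suppose there is no $2$-torsion. Every component then bounds a disk as in Theorem \ref{main-link}, and this disk meets exactly the components adjacent to it in the linking graph. The graph has a vertex of degree at most one. The corresponding component is a split unknot or a meridian of another component. If we delete it, the remaining components still bound such disks, and the linking graph still has no cycles. By induction $L$ is a forest of unknots.
\end{proof}

\begin{rmk}
For every non-trivial knot, Theorem \ref{main} and the spectral sequence give $\dim\mathrm{Kh}(K;\F)>\dim I^\sharp(K;\C)$. So Shumakovitch's conjecture holds for every knot whose Kronheimer--Mrowka spectral sequence to $I^\sharp$ degenerates over $\C$.
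\end{rmk}

\section{The next-to-top term in knot Floer homology}
In this section we prove Theorem \ref{main-HF}. The argument uses the theta graph of Section \ref{sec-theta}, but none of the results on instanton homology.

Let $F$ be a Seifert surface for $K$ of minimal genus $g\ge1$. Choose a closed curve $u\subset F$ and an arc $\alpha$ which crosses it once, and let $c$ be the circle around $\alpha$. Let $M$ be the sutured complement of $F$. For $s\in\{+1,0,-1\}$, let $K^s$ and $M^s$ be the results of $s$-surgery on $c$. By \cite[Theorem 1.5]{Juh-decomp}, we may put
\[
v=\dim\HFK(K,g)=\dim\SFH(M),\qquad v^s=\dim\HFK(K^s,[F],g)=\dim\SFH(M^s).
\]
We have $v>0$, since $M$ is taut \cite{Juh-decomp}. The variable $U$ lowers the Alexander grading by one, and we define
\[
\psi(K)=\dim\ker\big(U:\HFKm(K,g)\to\HFKm(K,g-1)\big).
\]

\begin{LE}\label{psi}
$2\psi(K)\ge v+v^{+1}-v^0$.
\end{LE}
\begin{proof}
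Let $f:\HFKm(K^{+1})\to\HFKm(K)$ be the map of the $(-1)$-framed handle along a parallel copy of $c$, summed over all $\mathrm{Spin}^c$ structures. It preserves the Alexander grading. In grading $g$ we have $\HFKm=\HFK$ for both knots. There $f$ is one of the maps in the surgery exact triangle for $K^{+1}$, $K$ and $K^0$ \cite[Theorem 8.2]{OS-knot}. So its rank in this grading is $\frac12(v+v^{+1}-v^0)$, and it suffices to show that $Uf=0$.

Regard $f$ as a decorated link cobordism map \cite{Zem}. Place the two base points so that both ends of $\alpha$ lie in the region of the variable $U$. Attaching a tube with both feet in this region multiplies the map by $U$ \cite[Section 3]{JMZ}. Take the tube formed by the saddle along $\alpha$ followed by its reverse. Between the two saddles, $c$ bounds a disk disjoint from the link. So the cobordism with the tube is a blow-up at a point away from the surface.

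By the blow-up formula \cite{OS-triangles}, the only $\mathrm{Spin}^c$ structures that contribute to $\HFKm$ are those with $\langle c_1,E\rangle=\pm1$. They come in pairs with equal maps, so the sum vanishes over $\F$.
\end{proof}

\begin{LE}\label{convex}
$v^{+1}+v^{-1}\ge2v^0$.
\end{LE}
\begin{proof}
There are exact triangles of handle maps \cite[Section 4]{GW}
\begin{gather*}
\cdots\to\SFH(M)\to\SFH(M^0)\xrightarrow{\ e\ }\SFH(M^{+1})\xrightarrow{\ f\ }\SFH(M)\to\cdots\\
\cdots\to\SFH(M)\to\SFH(M^{-1})\to\SFH(M^0)\xrightarrow{\ k\ }\SFH(M)\to\cdots
\end{gather*}
They give $2\rank f=v+v^{+1}-v^0$ and $2\rank k=v+v^0-v^{-1}$. So we must show that $\rank f\ge\rank k$.

The cobordism for $fe$ is a blow-up of the cobordism for $k$. Its exceptional sphere $E$ meets the middle level $M^{+1}$ in the core $c^*$ of the surgery. The manifold $M^{+1}$ is the complement of a Seifert surface in $S^3$, and $c^*$ links the curve $u$ on that surface once. So there is an affine function
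\[
h:\mathrm{Spin}^c(M^{+1})\to\Z\quad\text{with}\quad h(\mathfrak s+[c^*])=h(\mathfrak s)+1 .
\]
Extend scalars to $\F(t)$. Let $t^h$ be the automorphism of $\SFH(M^{+1})$ which multiplies the summand of $\mathfrak s$ by $t^{h(\mathfrak s)}$.

Write $k=\sum k_{\mathfrak t}$ as a sum over relative $\mathrm{Spin}^c$ structures \cite{Juh-cob}. Each $\mathfrak t$ has two extensions to the blow-up with $\langle c_1,E\rangle=\pm1$. By the blow-up formula both induce $k_{\mathfrak t}$, and the other extensions induce zero. The restrictions of these two extensions to $M^{+1}$ differ by $[c^*]$. The composition law therefore gives
\[
f\circ t^h\circ e=(1+t)\sum_{\mathfrak t}t^{m(\mathfrak t)}k_{\mathfrak t}
\]
for some integers $m(\mathfrak t)$. The sum on the right specializes to $k$ at $t=1$, so its rank over $\F(t)$ is at least $\rank k$. The left side has rank at most $\rank f$.
\end{proof}

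\begin{proof}[Proof of Theorem \ref{main-HF}]
Passing to the mirror $\bar K$ exchanges $v^{+1}$ and $v^{-1}$. Applying Lemma \ref{psi} to $K$ and $\bar K$, and then Lemma \ref{convex}, we obtain
\begin{equation}\label{sum}
\psi(K)+\psi(\bar K)\ \ge\ v+\tfrac12(v^{+1}+v^{-1}-2v^0)\ \ge\ v .
\end{equation}

Take a reduced model of the knot Floer complex over $\F[U,V]$, generated by $\HFK(K)$. Its differential is $U\Psi+V\Phi$ plus terms of higher order, where $\Psi$ raises the Alexander grading by one and $\Phi$ lowers it by one. The coefficient of $UV$ in $\partial^2=0$ is $\Psi\Phi+\Phi\Psi=0$. Since $\Psi$ vanishes on the top grading, the composite
\[
\HFK(K,g)\xrightarrow{\ \Phi\ }\HFK(K,g-1)\xrightarrow{\ \Psi\ }\HFK(K,g)
\]
is zero.

The second arrow has rank $\psi(K)$. The complex of $\bar K$ is the dual complex, so $\psi(\bar K)$ is the rank of $\Psi$ on $\HFK(K,-g)$. By the symmetry which exchanges $U$ and $V$, this is the rank of the first arrow. Hence
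\[
\dim\HFK(K,g-1)\ge\psi(K)+\psi(\bar K)\ge v .
\]

Finally, a non-zero element of $\HFKm(K,g)$ is not divisible by $U$. If it is killed by $U$, it spans a summand $\F[U]/(U)$. By \eqref{sum} there is such an element for $K$ or for $\bar K$. The torsion submodules of $\HFKm(K)$ and $\HFKm(\bar K)$ are isomorphic, so both have such a summand.
\end{proof}

\end{document}
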